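# Renormalized volume and large isoperimetric regions of Poincaré–Einstein manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vargas Pallete and Viana expressed the renormalized volume of an acylindrical or quasi-Fuchsian hyperbolic 3-manifold as an asymptotic difference of isoperimetric profiles. We prove such a formula for all Poincaré–Einstein manifolds, in every dimension, with no assumption on the topology or on the Yamabe type of the conformal infinity. The main step is to show that large isoperimetric regions are bounded by smooth graphs converging to Yamabe minimizers at infinity. We also obtain a sharp isoperimetric inequality, a sharp upper bound for the renormalized volume in dimension four, and an answer to a question of Vargas Pallete and Viana.

## 1. Introduction

A *Poincaré–Einstein (PE) manifold* $(X^{n+1},g)$, $n\ge2$, is a connected, $C^3$ conformally compact manifold with $\mathrm{Ric}=-ng$ and smooth conformal infinity $(N,\mathfrak c)$. For $n=2$ these are the convex co-compact hyperbolic 3-manifolds. Each $h\in\mathfrak c$ determines coordinates $(x,y)\in(0,x_0)\times N$ near infinity in which
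$$g=x^{-2}(dx^2+h_x),\qquad h_0=h.$$
We put $r=-\log x$. The *renormalized volume* $V_R(g,h)$ is the constant term in the expansion of the volume enclosed by $\{x=\epsilon\}$, and $L$ denotes the coefficient of $\log(1/\epsilon)$. The number $L$ depends only on $\mathfrak c$. For odd $n$, $L=0$ and $V_R$ does not depend on $h$.

Write $|\Omega|$ for volume, $P(\Omega)$ for perimeter, and $I(V)=I_g(V)=\inf\{P(\Omega):|\Omega|=V\}$.

### Previous results

Let $M$ be a convex co-compact hyperbolic 3-manifold with $\chi=\chi(N)<0$. Let $V_R(M)$ be the renormalized volume for the metric $h$ of curvature $-4$. Assuming that the boundary is incompressible, Vargas Pallete and Viana [VV] proved
$$V-\tfrac12 I(V)+\tfrac{\pi\chi}{2}\log\frac{2I(V)}{\pi|\chi|}\longrightarrow V_R(M)+\tfrac{\pi\chi}2\qquad(V\to\infty).\tag{1.1}$$
For acylindrical or quasi-Fuchsian $M$ they deduced their main theorem,
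$$V_R(M)-|\Omega_0|=\tfrac12\lim_{V\to\infty}\big(I^{\rm out}_{TG}(V)-I^{\rm out}_M(V)\big).\tag{1.2}$$
Here $\Omega_0$ is the region bounded by the outermost minimal surfaces. The profile $I_M^{\rm out}(V)$ is the least boundary area of a region containing $\Omega_0$ with volume $|\Omega_0|+V$. The subscript $TG$ refers to the deformation of $M$ with Fuchsian ends.

Related results for asymptotically hyperbolic 3-manifolds with spherical infinity appear in [Ch, JSZ, CESZ]. All these proofs use the Hawking mass and the Gauss–Bonnet theorem.

In higher dimensions, Mazzeo and Pacard [MP] constructed constant mean curvature (CMC) foliations near infinity. It is also known that the Cheeger constant equals $n$ exactly when $\mathfrak c$ has nonnegative Yamabe constant [HMR]. I know of no earlier description of the large isoperimetric regions, and no analogue of (1.1) or (1.2), for general PE manifolds with $n\ge3$.

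### New results

For Lipschitz $w$ on $N$ put
$$Q(w)=\frac{\int_N e^{(n-2)w}\big(R_h+(n-1)(n-2)|dw|^2\big)\,dv_h}{\big(\int_Ne^{nw}dv_h\big)^{(n-2)/n}},\qquad Y=\inf Q.$$
Thus $Y$ is the Yamabe constant, and $Y=4\pi\chi$ when $n=2$. Let $\mathcal Y$ be the set of unit-volume metrics in $\mathfrak c$ with scalar curvature identically $Y$. Call $h\in\mathcal Y$ *nondegenerate* if $\Delta_h+\frac{Y}{n-1}$ is invertible on functions of mean zero. This is automatic when $Y\le0$.

**Theorem A.** *Let $(X^{n+1},g)$ be any PE manifold.*

*(a) For each $h\in\mathfrak c$ there is a function $\Phi_h$, depending only on $(N,h)$, such that*
$$I_g(V)=\Phi_h(V)-nV_R(g,h)+O(V^{-1/n}).$$
*Hence, for any other PE manifold $(X',g')$ with the same conformal infinity,*
$$V_R(g,h)-V_R(g',h)=\frac1n\lim_{V\to\infty}\big(I_{g'}(V)-I_g(V)\big).$$

*(b) For $n=2,3,4$ respectively,*
$$I(V)=2V+\pi\chi\log(2V)-\pi\chi-2V_R(g,h)+o(1)\qquad(h\in\mathcal Y),$$
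$$I(V)=3V+\tfrac Y4(3V)^{1/3}-3V_R(g)+O(V^{-1/3}),$$
$$I(V)=4V+\tfrac Y{12}(4V)^{1/2}-L\log(4V)+L+\tfrac{Y^2}{144}-4\sup_{h\in\mathcal Y}V_R(g,h)+o(1).$$

*(c) If $n$ is odd and every $h\in\mathcal Y$ is nondegenerate, there are constants $\alpha_j$ with*
$$I(V)=nV+\sum_{j=1}^{(n-1)/2}\alpha_j(nV)^{1-2j/n}-nV_R(g)+O(V^{-1/n}).$$

In particular, the profile of a PE 4-manifold determines both $Y$ and $V_R$. Theorem A rests on the following result.

**Theorem B.** *Let $X\neq\mathbb H^{n+1}$ be PE and fix $h\in\mathfrak c$. Let $\Omega_i$ be isoperimetric regions with volumes $V_i\to\infty$. After passing to a subsequence, $\Omega_i$ is the region bounded by a graph*
$$r=\tfrac1n\log(nV_i)+w_i(y),\qquad w_i\to\omega\ \text{ in }C^\infty(N),\qquad e^{2\omega}h\in\mathcal Y.$$
*If $Y\le0$, the isoperimetric region of each large volume is unique, and the boundaries of these regions foliate the ends.*

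So large isoperimetric regions exhaust $X$, and their boundaries are smooth in every dimension. The next theorem sharpens [VV] in its original setting. Let $\mathring h^{(2)}$ be the trace-free part of the $x^2$ coefficient of $h_x$.

**Theorem C.** *Let $M$ be a convex co-compact hyperbolic 3-manifold with $\chi<0$.*

*(a) Let $h\in\mathcal Y$ and $q=\int_N|\mathring h^{(2)}|^2dv_h$. Whether or not the boundary is compressible,*
$$V-\tfrac12 I+\tfrac{\pi\chi}{2}\log\frac{2I}{\pi|\chi|}=V_R(M)+\tfrac{\pi\chi}2+\frac{q-6\pi^2\chi^2}{8I}+O(I^{-2}).$$

*(b) Suppose $M$ is acylindrical or quasi-Fuchsian and its ends are not all Fuchsian. Then $V_R(M)>|\Omega_0|$, and $I^{\rm out}_M(V)<I^{\rm out}_{TG}(V)$ for all $V\geq0$.*

Part (b) answers [VV, Question 6.9] and removes the hypothesis $V_R(M)>|\Omega_0|$ from [VV, Theorem 1.3]. It is the only result here whose proof relies on [VV].

**Theorem D.** *If $Y\ge0$, every set $\Omega\subset X$ of finite volume satisfies*
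$$n|\Omega|\le\Psi(P(\Omega)),\qquad \Psi(A):=\int_0^A\Big(1+\tfrac{Y}{n(n-1)}s^{-2/n}\Big)^{-1/2}ds.$$
*If moreover $n=3$, then*
$$V_R(g)\le\frac{4\pi^2}{3}\Big(\frac{Y}{Y(S^3)}\Big)^{3/2},$$
*with equality exactly for $\mathbb H^4$.*

## 2. Background

Mean curvature $H$ is the sum of the principal curvatures, positive on round balls. We use the following known facts.

**(F1) Normal form** [FG, G, CDLS]. For odd $n$, $h_x$ is smooth up to $x=0$. For $n=2$ it is a quadratic polynomial in $x^2$. For even $n\ge4$ it is polyhomogeneous, with first logarithm at order $x^n\log x$. The terms of order less than $n$ are even in $x$ and determined by $h$. Moreover $dv_{h_x}=v\,dv_h$, where
$$v=\sum_{0\le 2j\le n}v_{2j}x^{2j}+O(x^{n+1}),\qquad v_0=1,\quad v_2=-\frac{R_h}{4(n-1)}.$$
The displayed coefficients $v_{2j}$ are determined by $h$. We have $L=\int_Nv_n\,dv_h$, with $v_n=0$ for odd $n$. The expansions can be differentiated, so
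$$\Delta r=n+\frac{R_h}{2(n-1)}x^2+O(x^3),\qquad \nabla^2r=(1+O(x^2))(g-dr^2).\tag{2.1}$$
The coordinates of $\hat h=e^{2\omega}h$ satisfy $\hat r=r-\omega(y)+o(1)$ and $\hat y=y+o(1)$, with all derivatives in $(r,y)$. Hence Theorem B does not depend on the choice of $h$.

**(F2) The conformal infinity.** Either every component of $N$ has negative Yamabe constant, or $N$ is connected and $Y\ge0$ [WY, CG]. If $Y\le0$, then $\mathcal Y$ is a single metric.

If $X\ne\mathbb H^{n+1}$, then $(N,\mathfrak c)$ is not the round sphere [DJ, LQS]. For $n=2$ this forces $Y\le0$, since $\chi(N)$ is even. For $n\ge3$ it gives $Y<Y(S^n)$ by the Aubin–Schoen theorem. When $n\geq 3$ and $0\le Y<Y(S^n)$, the set $\mathcal Y$ is compact in $C^\infty$. In that case, if $Q(w_i)\to Y$ and $\int e^{nw_i}\to1$, a subsequence of $e^{(n-2)w_i/2}$ converges in $H^1$ to $e^{(n-2)\omega/2}$ with $e^{2\omega}h\in\mathcal Y$ [LP, Li].

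**(F3) Isoperimetric regions** [MN, Theorem 1.1 and §§2–3]. In a PE manifold they exist for all volumes and are bounded. Their boundaries are smooth with constant mean curvature $H$, outside a set of dimension at most $n-7$. The profile is positive and locally semiconcave, and
$$I'_+(V)\le H\le I'_-(V),\qquad II''\le n-(I')^2/n\quad\text{a.e.}\tag{2.2}$$

**(F4) Heintze–Karcher comparison** [HK], [Gr, Appendix C]. Let $\Omega$ be isoperimetric and put
$$\rho=\operatorname{dist}(\cdot,\Omega),\qquad \kappa=\max(H/n,0),\qquad J(t)=\cosh t+\kappa\sinh t.$$
Points of $\partial\Omega$ nearest to an exterior point are regular. Consequently $\Delta\rho\le nJ'(\rho)/J(\rho)$ in distributions on $X\setminus\overline\Omega$, and
$$|\{0<\rho\le t\}|\le P(\Omega)\int_0^tJ^n.$$

Given $h$, fix a large $r_0$ and let $K=X\setminus\{r>r_0\}$. Write $D_t=K\cup\{r<t\}$ and $N_t=\{r=t\}$.

## 3. Graphs near infinity

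### Volume and area

Let $D(\epsilon,w)$ be the region bounded by the graph $x=f:=\epsilon e^{-w(y)}$. Its perimeter is
$$\int_N f^{-n}v(f,y)\sqrt{1+f^2|dw|^2_{h_f}}\;dv_h.$$
By (F1), uniformly for $w$ in bounded subsets of $C^1(N)$,
$$|D(\epsilon,w)|=\sum_{2j<n}\epsilon^{2j-n}\mathcal V_j(w)+L\log\tfrac1\epsilon+\int_N v_nw+V_R(g,h)+O(\epsilon),\tag{3.1}$$
$$P(D(\epsilon,w))=\sum_{2j\le n}\epsilon^{2j-n}\mathcal P_j(w)+O(\epsilon).\tag{3.2}$$
Here $\mathcal V_j=\frac1{n-2j}\int v_{2j}e^{(n-2j)w}$. Each $\mathcal P_j$ is the integral of a polynomial in $e^w$ and $dw$ whose coefficients are determined by $h$. In particular,
$$\mathcal P_j(0)=\int v_{2j},\qquad \mathcal P_0=n\mathcal V_0=\int e^{nw},\qquad\mathcal P_1=\int e^{(n-2)w}\big(v_2+\tfrac12|dw|^2\big).$$
For $n\ge3$ it follows that
$$\mathcal P_1-n\mathcal V_1=c_nQ(w)\,\mathcal P_0^{1-2/n},\qquad c_n=\frac1{2(n-1)(n-2)}.\tag{3.3}$$
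Taking $h\in\mathcal Y$ and $w=0$ gives the upper bounds
$$I(V)-nV\le\begin{cases}(c_nY+o(1))(nV)^{1-2/n},&n\ge3,\\ O(1),&n=2,\ Y=0.\end{cases}\tag{3.4}$$

### Mean curvature

Put $W=(1+x^2|dw|^2_{h_x})^{1/2}$. The unit normal to the graph and to its translates in $r$ is $W^{-1}(\partial_r-x^2\nabla^{h_x}w)$. Its divergence is
$$H=\frac{n-x\partial_x\log v}{W}-x\partial_x(W^{-1})-x^2\operatorname{div}_{h_x}\big(W^{-1}\nabla^{h_x}w\big),$$
where $x$ is set equal to $\epsilon e^{-w}$ after differentiating. Thus
$$H=n+x^2\big(-a^{jk}\nabla_j\nabla_kw+B\big),\tag{3.5}$$
where $\nabla$ is the connection of $h$, and $a^{jk},B$ are functions of $(x,y,dw)$. When $x|dw|\le1$ they satisfy
$$|a^{jk}-h^{jk}|\le Cx^2(1+|dw|^2),\qquad |B|\le C(1+|dw|^2).\tag{3.6}$$

By (F1), $G(\epsilon,w):=\epsilon^{-2}(H-n)$ is a $C^1$ map from a neighborhood of $(0,0)$ in $[0,\infty)\times C^{k+2,\alpha}$ to $C^{k,\alpha}$. It is smooth if $n$ is odd or $n=2$. At $\epsilon=0$,
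$$G(0,w)=e^{-2w}\Big(-\Delta w-\tfrac{n-2}2|dw|^2+\tfrac{R_h}{2(n-1)}\Big)=\frac{R_{e^{2w}h}}{2(n-1)}.$$
The next lemma is the construction of [MP], in the form we need.

**Lemma 1.** *Let $h\in\mathcal Y$ be nondegenerate. For small $\epsilon\geq0$ there is a $C^1$ family $(w_\epsilon,\lambda_\epsilon)$ with $\int w_\epsilon=0$, $w_\epsilon\to0$ in $C^\infty$ as $\epsilon\to0$, and $\lambda_0=\frac Y{2(n-1)}$, such that $\partial D(\epsilon,w_\epsilon)$ has mean curvature $n+\lambda_\epsilon\epsilon^2$. These hypersurfaces foliate the ends. They are the only CMC graphs with $\epsilon$ and $\|w\|_{C^{2,\alpha}}$ small.*

*Proof.* The mean of $w$ can be absorbed into $\epsilon$, so we solve $G(\epsilon,w)=\lambda$ with $\int w=0$. The linearization in $(w,\lambda)$ at $\epsilon=0$, $w=0$ is
$$(\dot w,\dot\lambda)\mapsto-\big(\Delta+\tfrac Y{n-1}\big)\dot w-\dot\lambda,$$
which is an isomorphism. The implicit function theorem, applied for each $k$, gives existence and local uniqueness. The graphs foliate because $\partial_\epsilon(\epsilon e^{-w_\epsilon})>0$ for small $\epsilon$. ∎

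## 4. Proof of Theorem B when $Y<0$

Take $h\in\mathcal Y$, and let $\nu$ be the outward unit normal of the foliation in Lemma 1. Since $\lambda_0<0$, the mean curvature $H_\epsilon=n+\lambda_\epsilon\epsilon^2$ increases strictly to $n$ as $\epsilon\downarrow0$. Also, for some $c>0$ and large $r_1$,
$$0<\operatorname{div}\nu\le n-2ce^{-2r}\quad\text{on }\{r\ge r_1\}.$$

We cut off $\nu$ while keeping its divergence below $n$. Solve
$$\xi'+(n-2ce^{-2r})\xi=-ce^{-2r},\qquad\xi(r_1)=1.$$
The integrating factor is comparable to $e^{nr}$, and $\int^\infty e^{(n-2)r}dr=\infty$. So $\xi$ decreases to $0$ at some finite $r_2$.

Define a Lipschitz vector field by $Z=0$ on $D_{r_1}$, $Z=(1-\xi(r))\nu$ for $r_1\le r\le r_2$, and $Z=\nu$ for $r\geq r_2$. Then $|Z|\le1$. On the middle region,
$$\operatorname{div}Z\le-\xi'+(1-\xi)(n-2ce^{-2r})=n-ce^{-2r}.$$
Hence $\operatorname{div}Z$ is bounded on $D_{r_2}$ by a constant smaller than $n$. For small $\epsilon$ it follows that $\operatorname{div}Z<H_\epsilon$ a.e. in $D=D(\epsilon,w_\epsilon)$, and $\operatorname{div}Z>H_\epsilon$ outside $\overline D$.

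If $|\Omega|=|D|$, then
$$P(\Omega)\ge\int_\Omega\operatorname{div}Z=P(D)+\int_{\Omega\triangle D}|\operatorname{div}Z-H_\epsilon|.$$
So $D$ is the unique isoperimetric region of its volume. Since $n|D|=\epsilon^{-n}(1+o(1))$, Theorem B follows in this case. ∎

## 5. The conformal factor of an isoperimetric region

In this section $Y\ge0$. We use the distance from $\Omega$ to produce a metric in $\mathfrak c$. The distance from a point is used similarly in [DJ, LQS]. See also [JY] for Willmore-type inequalities derived from (F4).

**Proposition 2.** *Let $\Omega$ be isoperimetric, let $\kappa$ be as in (F4), and put $\tau=\frac{\kappa-1}{\kappa+1}$ and $m=\frac{n-2}2$. There is a Lipschitz function $\phi$ on $N$ such that:*

*(i) $\Omega\setminus K\subset\{r\le\phi(y)\}$;*

*(ii) $\int_Ne^{n\phi}\le\big(\frac{1+\kappa}2\big)^nP(\Omega)$;*

*(iii) for every Lipschitz $\zeta\ge0$,*
$$\int_Ne^{m\phi}\Big(\langle d\phi,d\zeta\rangle+\frac{R_h}{2(n-1)}\zeta\Big)\le2n\tau\int_Ne^{(m+2)\phi}\zeta.$$

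*Proof.* Constants in this proof may depend on $\Omega$. Choose $r_1$ large with $\overline\Omega\subset D_{r_1}$. Consider a unit-speed minimizing geodesic from $\Omega$ to a point with $r>r_1$. After its last crossing of $N_{r_1}$ we have $\dot r\ge0$, because $r$ is convex there. By (2.1), $z=1-\dot r^2$ satisfies
$$\dot z\le-2(1-Ce^{-2r})\dot r z.$$
Hence $z\le Ce^{-2r}$.

Put $\psi=r-\rho$. Where $\rho$ is differentiable and $r>r_1$, we have $x^2|d_y\psi|^2_{h_x}=z$ and $\partial_r\psi=1-\sqrt{1-z}$. Therefore
$$|d_y\psi|\le C,\qquad e^{2r}\partial_r\psi=\tfrac12|d_y\psi|_{h_x}^2+O(x^2).\tag{5.1}$$
So $\psi(r,\cdot)$ converges uniformly, as $r\to\infty$, to a Lipschitz function $\phi$.

Since $\rho$ is 1-Lipschitz, $\psi$ is nondecreasing in $r$ on the whole collar. Also $\psi=r$ on $\Omega$. This gives (i). Next,
$$|\{\rho\le t\}|=(1+o(1))\frac{e^{nt}}n\int_N e^{n\phi}\qquad(t\to\infty),$$
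and comparison with (F4) gives (ii).

For (iii), note that $J'/J=1+2\tau e^{-2t}+O(e^{-4t})$. By (F4) and (2.1), in distributions near infinity,
$$-\Delta\psi\le x^2\Big(2n\tau e^{2\psi}-\frac{R_h}{2(n-1)}+O(x)\Big).$$
Take $\eta\in C_c^\infty(\mathbb R)$ with $\eta\ge0$ and $\int\eta=1$. Test this inequality against $\eta(r-t)e^{(2-n)r}e^{m\psi}\zeta(y)$. As $dv_g=e^{nr}v\,dr\,dv_h$, the left side becomes
$$\iint e^{m\psi}\Big[\eta\langle d_y\psi,d\zeta\rangle_{h_x}+m\eta\zeta|d_y\psi|^2_{h_x}+\zeta e^{2r}\partial_r\psi\,\big(\eta'-2m\eta+m\eta\,\partial_r\psi\big)\Big]v\,dr\,dv_h.$$
By (5.1), the term $m\eta\zeta|d_y\psi|^2$ cancels the term containing $-2m\eta$, up to $O(x^2)$. The term containing $(\partial_r\psi)^2$ is also $O(x^2)$. The term containing $\eta'$ contributes at most $C\int|\eta'|$ in absolute value.

Let $t\to\infty$. Then $d_y\psi(t+\cdot,\cdot)\to d\phi$ weakly-$*$, and we obtain (iii) up to an error $C\int|\eta'|$. We can choose $\eta$ to make this error arbitrarily small. ∎

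Take $\zeta=e^{m\phi}$ in (iii). Since $Y\ge0$, this forces $\tau\ge0$, so $H=n\kappa\geq n$. Together with (ii), it gives
$$Y\le Q(\phi)\le4n(n-1)\tau\Big(\int_Ne^{n\phi}\Big)^{2/n}\le n(n-1)\Big(\frac{H^2}{n^2}-1\Big)P(\Omega)^{2/n}.\tag{5.2}$$
By (2.2),
$$I'\ge n\Big(1+\frac Y{n(n-1)}I^{-2/n}\Big)^{1/2}\quad\text{a.e.}\tag{5.3}$$
In particular $I'\ge n$, and (2.2) then gives $I''\le0$ a.e. Since $I$ is locally semiconcave, $F(V)=I(V)-nV$ is nonnegative, nondecreasing and concave.

**Lemma 3.** *If $Y\geq0$ and $X\ne\mathbb H^{n+1}$, then $I(V)\sim nV$ and*
$$I'_\pm(V)=n+\Big(\frac Y{2(n-1)}+o(1)\Big)(nV)^{-2/n}.$$
*In particular, the right side of (5.2) tends to $Y$ as $|\Omega|\to\infty$.*

*Proof.* We have $I\sim nV$ by (3.4). If $n\ge3$, integrating (5.3) gives a lower bound matching (3.4), so
$$F=(c_nY+o(1))(nV)^{1-2/n}.$$
By concavity, $F'_\pm(V)$ lies between the difference quotients on $[V,(1+\delta)V]$ and $[(1-\delta)V,V]$. Let $V\to\infty$ and then $\delta\to0$.

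If $n=2$, then $Y=0$ and $F$ has a finite limit. So $0\le VF'_\pm(V)\le2(F(V)-F(V/2))\to0$. ∎

## 6. Proof of Theorem B when $Y\ge0$

Put $T_i=\frac1n\log(nV_i)$. Constants are now independent of $i$.

### Step 1. Convergence in volume

Let $\phi_i$ be given by Proposition 2, and let $U_i=K\cup\{r\le\phi_i\}\supset\Omega_i$. By (ii) and Lemma 3, $\int e^{n\phi_i}\le(1+o(1))nV_i$. On the other hand,
$$V_i\le|U_i|\le\frac1n\int e^{n\phi_i}+C\int e^{(n-1)\phi_i}+C.$$
By Hölder's inequality the last two terms are $o(V_i)$. Hence
$$|U_i\setminus\Omega_i|=o(V_i),\qquad\int_Ne^{n(\phi_i-T_i)}\to1.\tag{6.1}$$

We claim that, along a subsequence, $e^{n(\phi_i-T_i)}\to e^{n\omega}$ in $L^1$ with $e^{2\omega}h\in\mathcal Y$. For $n\ge3$, (5.2) and Lemma 3 give $Q(\phi_i-T_i)\to Y$, so the claim follows from (F2).

For $n=2$, take $h$ flat of unit area. We use the argument of Brezis and Merle [BM]. By (iii), $-\Delta\phi_i\le4\tau_ie^{2\phi_i}$. The right side is nonnegative, and its integral tends to $0$ by (5.2) and Lemma 3. Since $\Delta\phi_i$ has integral zero, it is a measure with total variation $\mu_i\to0$. Let $\Gamma$ be the Green function and $\bar\phi_i$ the mean of $\phi_i$. Green's formula and Jensen's inequality give
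$$\int_Ne^{2|\phi_i-\bar\phi_i|}\le\sup_{y'}\int_Ne^{2\mu_i|\Gamma(y,y')|}dv_h(y)\to1.$$
With (6.1), this proves the claim with $\omega=0$.

The claim and (6.1) give $|\Omega_i\triangle D(e^{-T_i},\omega)|=o(V_i)$. Now replace $h$ by $e^{2\omega}h\in\mathcal Y$. By (F1), in the new coordinates,
$$|\Omega_i\triangle D_{T_i}|=o(e^{nT_i}).\tag{6.2}$$

### Step 2. A slicing inequality

Steps 2–4 improve (6.2) by a truncation argument in the style of De Giorgi. Fix $\delta\in(0,1)$, take $i$ large, and drop the index $i$.

Fix a smooth vector field $Z$ with $|Z|\le1$ and $Z=\nabla r$ outside $K$. By (2.1), outside $K$,
$$|\operatorname{div}Z-n|\le Ce^{-\gamma r}.$$
Here we take $\gamma=2$ if $n\ge3$. If $n=2$, then $R_h=0$ and we take $\gamma=3$.

Let $\nu$ be the outer normal on the reduced boundary $\partial^*\Omega$. The *excess* in a set $U$ is
$$E(U)=\int_{\partial^*\Omega\cap U}(1-\langle\nu,Z\rangle)\ge0.$$
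The slices $N_s$ are connected, and after rescaling they are uniformly bi-Lipschitz to $(N,h)$. They therefore satisfy a uniform isoperimetric inequality. For an interval $S\subset(r_0,\infty)$ and $U=\{r\in S\}$, the coarea formula and Cauchy–Schwarz give
$$\begin{aligned}\int_S\min\{\mathcal H^n(N_s\cap\Omega),\mathcal H^n(N_s\setminus\Omega)\}^{1-\frac1n}ds&\le C\int_{\partial^*\Omega\cap U}\sqrt{1-\langle\nu,\nabla r\rangle^2}\\&\le C\big(E(U)\,P(\Omega;U)\big)^{1/2}.\end{aligned}\tag{6.3}$$
Statements below that involve slices are understood for almost all $s$ and $t$.

### Step 3. $D_{T-2\delta}\subset\Omega$ up to a null set

For $r_0\le t\le T$ put
$$b(t)=|D_t\setminus\Omega|,\quad a(t)=b'(t)=\mathcal H^n(N_t\setminus\Omega),\quad p(t)=P(\Omega;D_t),\quad E(t)=E(D_t).$$
Compare $\Omega$ with $\Omega\cup D_t$. Since $I'\ge n$, we have $P(\Omega)-p+a\ge I(V+b)\ge I(V)+nb$. This and the divergence theorem give
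$$a\ge p+nb,\qquad a-p+E=\int_{D_t\setminus\Omega}\operatorname{div}Z.\tag{6.4}$$
The inequality shows that $e^{-nt}b(t)$ is nondecreasing. By (6.2), it is therefore $o(1)$ uniformly for $t\le T$.

Use (6.4), integration by parts, and $b(s)\le e^{n(s-t)}b(t)$ to get
$$E(t)\le\int_{D_t\setminus\Omega}(\operatorname{div}Z-n)\le Cb(r_0)+C\int_{r_0}^te^{-\gamma s}b'(s)\,ds\le Ce^{-2t}b(t).$$
For $s\le t$, (6.4) also gives
$$a(s)\le p(s)+Cb(s)\le p(t)+Cb(t)\le Ca(t).$$
Averaging over $t\in[s,s+\delta]$ gives $a(s)\le C\delta^{-1}b(s+\delta)$. For large $i$ this implies $a(s)\le\frac12\mathcal H^n(N_s)$ whenever $s\le T-\delta$.

Suppose $b(T-2\delta)>0$, and let $t\in[T-2\delta,T-\delta]$. Then $b(r_0)\le b(t)/2$. Applying (6.3) with $S=(r_0,t)$ gives
$$c\,a(t)^{-1/n}b(t)\le\int_{r_0}^ta^{1-1/n}\le C\big(e^{-2T}b(t)a(t)\big)^{1/2}.$$
Thus $b'\ge c(e^{2T}b)^{n/(n+2)}$ on this interval. Integrating gives $b(T)\ge c\,\delta^{(n+2)/2}e^{nT}$, which contradicts (6.2) for large $i$.

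### Step 4. $\Omega\subset D_{T+2\delta}$ up to a null set

For $t\ge T$ now put
$$b(t)=|\Omega\setminus D_t|,\quad a(t)=-b'(t),\quad p(t)=P(\Omega;\{r>t\}),\quad E(t)=E(\{r>t\}).$$
By (6.2), $b\le b(T)=o(e^{nT})$. By Lemma 3, $I'\le n+Ce^{-2T}$ on $[V/2,V]$. Comparison with $\Omega\cap D_t$ and the divergence theorem give
$$p-a\le(n+Ce^{-2T})b,\qquad p-a-E=\int_{\Omega\setminus D_t}\operatorname{div}Z\ge(n-Ce^{-2T})b\ge0.$$
Hence $E\le Ce^{-2T}b$ and $p\le a+Cb$. Also $a(s)\le p(s)\le p(t)$ for $s\ge t$.

Averaging $p\le a+Cb$ over $[T,T+\delta]$ gives $p(T+\delta)\le C\delta^{-1}b(T)$. So $a(s)\le\frac12\mathcal H^n(N_s)$ for $s\ge T+\delta$.

Suppose $b(T+2\delta)>0$. For $t\in[T+\delta,T+2\delta]$, (6.3) with $S=(t,\infty)$ gives
$$p^{-1/n}b\le C(e^{-2T}bp)^{1/2},\qquad\text{so}\qquad p\ge c(e^{2T}b)^{n/(n+2)}.$$
Since $b=o(e^{nT})$, we have $b=o\big((e^{2T}b)^{n/(n+2)}\big)$. Therefore
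$$-b'\ge p-Cb\ge c(e^{2T}b)^{n/(n+2)}.$$
Again $b(T)\ge c\,\delta^{(n+2)/2}e^{nT}$, a contradiction.

### Step 5. Smooth convergence

Since $\delta$ was arbitrary, $\sup_{\partial\Omega_i}|r-T_i|\to0$. For any points $q_i\in N_{T_i}$, the pointed manifolds $(X,g,q_i)$ converge smoothly to $\mathbb H^{n+1}$. The sets $D_{T_i}$, and hence $\Omega_i$, converge locally in volume to a horoball.

By Lemma 3,
$$P(\Omega_i)\le P(\Omega')+(n+1)|\Omega'\triangle\Omega_i|\quad\text{whenever }|\Omega'\triangle\Omega_i|\le V_i/2.$$
So the $\Omega_i$ are uniform almost minimizers, and their perimeter measures converge to that of the horoball [Ma, Chapter 21]. Their mean curvatures $H_i$ are bounded. Allard's theorem [S] then shows that near $q_i$ the boundary is a single graph converging in $C^1$ to the horosphere.

As the $q_i$ were arbitrary, $\Omega_i=D(\epsilon_i,w_i)$ for large $i$, with $\epsilon_i=e^{-T_i}$, $w_i$ smooth, and
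$$\|w_i\|_\infty+\epsilon_i\|dw_i\|_\infty\to0.$$

By Lemma 3, $H_i-n=O(\epsilon_i^2)$. Thus (3.5) and (3.6) give
$$|\Delta_hw_i|\le o(1)|\nabla^2w_i|+C(1+|dw_i|^2).$$
Fix $\ell>n$. The $L^\ell$ estimate for $\Delta_h$ and the Gagliardo–Nirenberg inequality $\|dw\|_{2\ell}^2\le C\|w\|_\infty\|\nabla^2w\|_\ell$ yield
$$\|w_i\|_{W^{2,\ell}}\le o(1)\|w_i\|_{W^{2,\ell}}+C.$$
So $w_i$ is bounded in $C^{1,\alpha}$ for some $\alpha>0$. Schauder estimates for (3.5) then bound all derivatives. Hence $w_i\to0$ in $C^\infty$.

If $Y=0$, then $\mathcal Y$ is a single nondegenerate metric. By Lemma 1, every large isoperimetric region is then bounded by a leaf of its foliation, which gives uniqueness. This completes the proof of Theorem B. ∎

## 7. Proofs of Theorems A and D

The space $\mathbb H^{n+1}$ is the only PE manifold with its conformal infinity, so (a) is trivial for it. Its isoperimetric regions are the balls $D_t$ with $h\in\mathcal Y$, so the computations for (b) below apply with $w=0$. It does not satisfy the hypothesis of (c). We therefore assume $X\ne\mathbb H^{n+1}$ in proving Theorem A.

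**Proof of A(a).** Let $A_w(V)$ be the perimeter of the region $D(\epsilon,w)$ that has volume $V$. Put
$$\Lambda=1+\max\{\|\omega\|_{C^1}:e^{2\omega}h\in\mathcal Y\}.$$
By Theorem B, for all large $V$,
$$I(V)=\inf_{\|w\|_{C^1}\le\Lambda}A_w(V).\tag{7.1}$$

Let $\mathcal V(\epsilon,w)$ and $\mathcal P(\epsilon,w)$ be the right sides of (3.1) and (3.2), with $V_R$ and the error terms deleted. They depend only on $(N,h)$. Define $\varphi_w$ for large arguments by $\varphi_w(\mathcal V(\epsilon,w))=\mathcal P(\epsilon,w)$. Then
$$\varphi_w'=\partial_\epsilon\mathcal P/\partial_\epsilon\mathcal V=n+O(\epsilon^2).$$
Uniformly for $\|w\|_{C^1}\le\Lambda$, we get
$$A_w(V)=\varphi_w\big(V-V_R+O(\epsilon)\big)+O(\epsilon)=\varphi_w(V)-nV_R+O(V^{-1/n}).$$
Take $\Phi_h=\inf_{\|w\|_{C^1}\le\Lambda}\varphi_w$. ∎

**Proof of A(b).** For $n=2$, take $h\in\mathcal Y$, so that $L=-\pi\chi$. By Theorem B the isoperimetric region is $D((2V)^{-1/2},w)$ with $w\to0$. Then (3.1) and (3.2) give
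$$I-2V=L-L\log(2V)-2V_R(g,h)+o(1).$$

For $n=3$, (3.1) gives $\epsilon^{-1}\mathcal P_0^{1/3}=(3V)^{1/3}+O(\epsilon)$. By (3.1)–(3.3), uniformly for $\|w\|_{C^1}\le\Lambda$,
$$A_w(V)=3V+\tfrac14Q(w)(3V)^{1/3}-3V_R+O(V^{-1/3}).$$
Now take the infimum in (7.1).

For $n=4$, let $h\in\mathcal Y$, and let $V\to\infty$ and $w\to0$ in $C^1$. Then $4\mathcal V_1\to-Y/6$, so (3.1) gives
$$\epsilon^{-2}\mathcal P_0^{1/2}=(4V)^{1/2}+\tfrac Y{12}+o(1).$$
Hence
$$A_w(V)=4V+\tfrac{Q(w)}{12}(4V)^{1/2}+\tfrac{Y^2}{144}+L-L\log(4V)-4V_R(g,h)+o(1).$$
Taking $w=0$ for each $h\in\mathcal Y$ gives the upper bound for $I$. By Theorem B, every sequence of volumes tending to infinity has a subsequence along which $I(V)$ has the displayed form, for some $h\in\mathcal Y$. Since $Q(w)\ge Y$, the lower bound follows. ∎

**Proof of A(c).** The set $\mathcal Y$ is compact, and it is discrete by nondegeneracy. So it is finite. By Theorem B and Lemma 1, for large $V$ the profile $I(V)$ is the least area among the leaves enclosing volume $V$ in the corresponding finitely many foliations.

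Fix one of these foliations. Call a function of $\epsilon$ *almost even* if it is an even polynomial plus $O(\epsilon^{n-1})$. By (F1), the Taylor series of $G$ in $\epsilon$ has no odd powers below order $n$. Implicit differentiation shows that the same holds for $w_\epsilon$. By (3.1), (3.2) and the identity $\mathcal P_0=n\mathcal V_0$, both
$$\epsilon^nnV\qquad\text{and}\qquad\epsilon^{n-2}(P-nV+nV_R)$$
are almost even along the foliation. The first tends to $1$.

Put $\sigma=(nV)^{-1/n}$. Then $\sigma/\epsilon$ is almost even in $\epsilon$, so $\epsilon/\sigma$ is almost even in $\sigma$. Therefore $\sigma^{n-2}(P-nV+nV_R)$ is almost even in $\sigma$. This is the stated expansion for one foliation. The minimum of finitely many such expansions has the same form. ∎

**Proof of Theorem D.** By (5.3), $\Psi(I(V))-nV$ is nondecreasing. It tends to $0$ as $V\to0$, which proves the isoperimetric inequality.

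Let $n=3$ and $k=Y/6$. Direct integration gives
$$\Psi(A)=(A^{2/3}-2k)\sqrt{A^{2/3}+k}+2k^{3/2}=A-\tfrac Y4A^{1/3}+2k^{3/2}+o(1)$$
as $A\to\infty$. By Theorem A(b),
$$0\le\lim_{V\to\infty}\big(\Psi(I(V))-3V\big)=2k^{3/2}-3V_R.$$
Since $Y(S^3)=6(2\pi^2)^{2/3}$, this is the stated bound. Equality holds for $\mathbb H^4$.

Conversely, equality and monotonicity force $\Psi(I(V))=3V$ for all $V$. Because $X$ has bounded geometry, its profile is asymptotically Euclidean at small volumes [Na]:
$$V\sim\tfrac14(2\pi^2)^{-1/3}I^{4/3}\qquad(V\to0).$$
This excludes $k=0$, for which $\Psi(A)=A$. For $k>0$ we have $\Psi(A)\sim\frac34k^{-1/2}A^{4/3}$ as $A\to0$, so $k=(2\pi^2)^{2/3}$. Thus $Y=Y(S^3)$, and $X=\mathbb H^4$ by (F2). ∎

## 8. Proof of Theorem C

**Part (a).** Since $h_x$ is even in $x$, Lemma 1 gives $w_\epsilon=O(\epsilon^2)$ in $C^2$. The shape operator of the isoperimetric surface is therefore
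$$S=\mathrm{Id}-\epsilon^2h^{-1}h^{(2)}+O(\epsilon^4),$$
and its area is $I=\epsilon^{-2}+O(1)$. So $\int|\mathring S|^2=q/I+O(I^{-2})$. The Gauss equation and Gauss–Bonnet give
$$\frac{H^2}4=1+\frac{2\pi\chi}I+\frac q{2I^2}+O(I^{-3}).$$
Hence
$$\frac{dV}{dI}=\frac1H=\frac12-\frac{\pi\chi}{2I}-\frac{q-6\pi^2\chi^2}{8I^2}+O(I^{-3}).$$
Integrate this identity. The constant of integration is determined by Theorem A(b) and the scaling rule
$$V_R(g,c^2h)=V_R(g,h)-\pi\chi\log c,$$
applied with $c^2=\pi|\chi|/2$. This gives (a). ∎

By Theorem B, $I^{\rm out}_M(V)=I(V+|\Omega_0|)$ for large $V$. When the ends are Fuchsian, $V_R=|\Omega_0|$. So (a) also recovers (1.2).

**Part (b).** Write $A=I^{\rm out}_M$. We use the following results of [VV, §2, in particular Lemmas 2.2 and 2.5]. The function $A$ is locally absolutely continuous and strictly increasing, and the Hawking mass
$$\mathfrak m(V)=\sqrt A\,\big(2\pi\chi+A-\tfrac14(A'_+)^2A\big)$$
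is nondecreasing. Integrating a Hawking mass bound to estimate volume is an idea of Bray, used also in [BC].

Put $a=2\pi|\chi|$, $A=as^2$ and $\operatorname{area}(\partial\Omega_0)=as_0^2$. The boundary is counted twice if $\Omega_0$ is a single surface. Since $\partial\Omega_0$ is minimal and not totally geodesic, Gauss–Bonnet gives $s_0<1$. Thus $\mu:=s_0-s_0^3>0$.

Parallel surfaces to $\partial\Omega_0$ give $A(V)\le as_0^2+CV^2$. The divergence theorem, applied to a compactly supported extension of the unit normal of length at most one, gives $A(V)\ge as_0^2-CV$. Since $A$ is increasing, it follows that $A(0+)=as_0^2$ and $\liminf_{V\to0}A'_+=0$. Monotonicity now gives $\mathfrak m\ge-a^{3/2}\mu$, that is,
$$\tfrac14s^2(A')^2\le s^2-1+\mu/s=:z(s)^2.\tag{8.1}$$

The right side vanishes at $s_0$ and is nonnegative for $s>s_0$. Its derivative at $s_0$ is therefore nonnegative, which means $\mu\le2s_0^3$. For $s>s_0$ put $\beta=\mu/(2s^3)\in(0,1)$. Then
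$$z\,\frac{dz}{ds}=s(1-\beta),\qquad1+z^2=s^2(1+2\beta).$$
Integrating (8.1), and using $(1-\beta)^{-1}>\sqrt{1+2\beta}$, gives for $V>0$
$$V\ge a\int_{s_0}^{s(V)}\frac{s^2\,ds}{z}=a\int_0^{z(s(V))}\frac{s\,dz}{1-\beta}=a\int_0^{z(s(V))}\sqrt{1+z^2}\,dz+\vartheta(V),$$
where $\vartheta$ is positive and increasing.

For Fuchsian ends, the outermost isoperimetric surfaces are the equidistant ones. Thus $I^{\rm out}_{TG}$ takes the value $a(1+z^2)$ at volume $a\int_0^z\sqrt{1+u^2}\,du$. Since $s^2<1+z^2$, we obtain
$$I^{\rm out}_M(V)<I^{\rm out}_{TG}\big(V-\vartheta(V)\big)<I^{\rm out}_{TG}(V).$$
At $V=0$ the required inequality is $s_0<1$. Finally, $(I^{\rm out}_{TG})'\to2$, so (1.2) gives $V_R(M)-|\Omega_0|\ge\vartheta(1)>0$. ∎

## References

- [BC] S. Brendle, O. Chodosh, *A volume comparison theorem for asymptotically hyperbolic manifolds*, Comm. Math. Phys. 332 (2014).
- [BM] H. Brezis, F. Merle, *Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions*, Comm. PDE 16 (1991).
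- [CDLS] P. Chruściel, E. Delay, J. Lee, D. Skinner, *Boundary regularity of conformally compact Einstein metrics*, J. Differential Geom. 69 (2005).
- [CESZ] O. Chodosh, M. Eichmair, Y. Shi, J. Zhu, *Characterization of large isoperimetric regions in asymptotically hyperbolic initial data*, arXiv:1804.00447.
- [CG] M. Cai, G. Galloway, *Boundaries of zero scalar curvature in the AdS/CFT correspondence*, Adv. Theor. Math. Phys. 3 (1999).
- [Ch] O. Chodosh, *Large isoperimetric regions in asymptotically hyperbolic manifolds*, arXiv:1403.6108.
- [DJ] S. Dutta, M. Javaheri, *Rigidity of conformally compact manifolds with the round sphere as the conformal infinity*, Adv. Math. 224 (2010).
- [FG] C. Fefferman, C. R. Graham, *The Ambient Metric*, Princeton, 2012.
- [G] C. R. Graham, *Volume and area renormalizations for conformally compact Einstein metrics*, Rend. Circ. Mat. Palermo Suppl. 63 (2000).
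- [Gr] M. Gromov, *Metric Structures for Riemannian and Non-Riemannian Spaces*, Birkhäuser, 1999.
- [HK] E. Heintze, H. Karcher, *A general comparison theorem with applications to volume estimates for submanifolds*, Ann. Sci. ENS 11 (1978).
- [HMR] O. Hijazi, S. Montiel, S. Raulot, *The Cheeger constant of an asymptotically locally hyperbolic manifold and the Yamabe type of its conformal infinity*, arXiv:1909.04902.
- [JSZ] D. Ji, Y. Shi, B. Zhu, *Exhaustion of isoperimetric regions in asymptotically hyperbolic manifolds with scalar curvature $R\ge-6$*, arXiv:1512.02732.
- [JY] X. Jin, J. Yin, *Willmore-type inequality for closed hypersurfaces in complete manifolds with Ricci curvature bounded below*, arXiv:2402.02465.
- [Li] P.-L. Lions, *The concentration-compactness principle in the calculus of variations. The limit case, I and II*, Rev. Mat. Iberoamericana 1 (1985).
- [LP] J. Lee, T. Parker, *The Yamabe problem*, Bull. AMS 17 (1987).
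- [LQS] G. Li, J. Qing, Y. Shi, *Gap phenomena and curvature estimates for conformally compact Einstein manifolds*, Trans. AMS 369 (2017).
- [Ma] F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge, 2012.
- [MN] A. Mondino, S. Nardulli, *Existence of isoperimetric regions in non-compact Riemannian manifolds under Ricci or scalar curvature conditions*, arXiv:1210.0567.
- [MP] R. Mazzeo, F. Pacard, *Constant curvature foliations on asymptotically hyperbolic spaces*, arXiv:0710.2298.
- [Na] S. Nardulli, *The isoperimetric profile of a noncompact Riemannian manifold for small volumes*, arXiv:1009.0319.
- [S] L. Simon, *Lectures on Geometric Measure Theory*, ANU, 1983.
- [VV] F. Vargas Pallete, C. Viana, *Isoperimetric interpretation for the renormalized volume of convex co-compact hyperbolic 3-manifolds*, arXiv:2105.11540.
- [WY] E. Witten, S.-T. Yau, *Connectedness of the boundary in the AdS/CFT correspondence*, Adv. Theor. Math. Phys. 3 (1999).
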